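\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dn}[1]{[\![#1]\!]}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Nonlinear inviscid damping with nonvanishing vorticity at a wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional Euler equations above a flat wall, near an analytic, spectrally stable, monotone shear flow. For analytic perturbations of size $\eps$ we prove inviscid damping at the linear rates up to time $e^{c/\eps}$. Neither the vorticity nor the curvature of the shear flow is required to vanish at the wall. We also determine the nonlinear boundary effect: the wall vorticity follows an explicitly solvable equation in the time $\log t$, and it leaves a logarithmic layer in the mean flow. As a consequence, the exponential time scale in our estimates is optimal whenever the wall vorticity is not constant.
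\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main equations}
Let $(x,y)\in\T\times[0,\infty)$, where $\T=\R/2\pi\mathbb Z$. We write $\av f$ for the average of $f$ in $x$, $\wt f=f-\av f$, and $f_k$ for the Fourier coefficients in $x$. For a velocity field $(b(y),0)+u$, the Euler equations read
\begin{equation}\label{euler}
\left\{\begin{array}{l}
\p_t\omega+(b+u^x)\p_x\omega+u^y\p_y\omega=b''u^y,\qquad \omega|_{t=0}=\omega_0,\\
\operatorname{div}u=0,\qquad \omega=\p_xu^y-\p_yu^x,\qquad u^y|_{y=0}=\av{u^x}|_{y=0}=0.
\end{array}\right.
\end{equation}
The circulation along the wall is conserved, so the last condition only fixes a Galilean frame. We work with classical solutions for which $u,\nabla u,\nabla\omega$ are bounded on bounded time intervals.

Fix $\lambda\in(0,1)$ and let $\Sigma_\lambda=\{y\in\mathbb C:|\operatorname{Im}y|<\lambda(\lambda+\operatorname{Re}y)\}$. We make two assumptions on the background flow.
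\begin{itemize}
\item[(A1)] $b$ is real on $[0,\infty)$, $b(0)=0$ and $\inf_{y\ge0}b'>0$. Moreover $b$ is holomorphic in $\Sigma_\lambda$, where $|b''(y)|\le\lambda^{-1}e^{-\lambda|y|}$.
\item[(A2)] For each integer $k\geq1$, the operator $L_k=b+b''(k^2-\p_y^2)^{-1}$, defined with the Dirichlet condition, has no eigenvalue in $L^2(0,\infty)$.
\end{itemize}
Examples are the Couette flow and, by Rayleigh's argument, all flows in (A1) without inflection points, such as $y+a(1-e^{-y})$ with $a>-1$. The initial vorticity is real on $\T\times[0,\infty)$, and
\begin{equation}\label{data}
\omega_0\text{ is holomorphic in }\{|\operatorname{Im}x|<\lambda\}\times\Sigma_\lambda,\qquad|\omega_0(x,y)|\le\eps(1+|y|)^{-2}.
\end{equation}
Nothing is assumed about $b''(0)$ or about the trace $\theta_0(x):=\omega_0(x,0)$.

\subsection{Background on inviscid damping and boundary effects}
The decay of velocity perturbations by shear mixing goes back to Orr \cite{Orr}. For the linearization at a monotone flow in a channel, Wei, Zhang and Zhao \cite{WZZ} obtained the rates $t^{-1}$ for $\wt{u^x}$ and $t^{-2}$ for $u^y$. Zillinger \cite{Zi} found that the vorticity profile becomes singular at the walls, and Jia \cite{J} identified the leading terms of the stream function. Lu \cite{Lu}, whose paper is our starting point, described the singularities to all orders. In his expansion a wall contributes a profile of its own, which is as large as the interior one unless the vorticity vanishes on that wall.

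Nonlinear inviscid damping was proved by Bedrossian and Masmoudi \cite{BM} for Gevrey perturbations of Couette flow on $\T\times\R$. Obstructions at lower regularity are given in \cite{LZ,DM}. In a channel, Ionescu and Jia \cite{IJ1,IJ2} and Masmoudi and Zhao \cite{MZ} treated monotone flows for which $\omega_0$ and $b''$ are supported away from the walls. Guo and Luo obtained damping on long finite intervals for Sobolev data on $\T\times\R$ \cite{GL1}, and found a different mechanism in non-periodic domains \cite{GL2}.

The result closest to ours is due to He, Iyer and Zhao \cite{HIZ}. For Couette flow in a channel they prove global damping when $\omega_0$ vanishes at the walls to infinite order, at a rate $\exp(-c\operatorname{dist}^{-\alpha})$ with $\alpha>1$. We know of no earlier nonlinear damping theorem for periodic Euler flows that allows a nonconstant trace.

This case is critical. For linearized Couette flow and $k\ne0$,
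\[
u^x_k(t,0)=\int_0^\infty e^{-|k|y-ikty}\omega_{0,k}(y)\,dy=\frac{\theta_{0,k}}{ikt}+O(t^{-2}).
\]
Hence the nonlinear term $u^x\p_x\omega$ has size $\eps^2/t$ on the wall, which is not integrable. In addition, the uniform smoothness of the profile, on which the proofs in \cite{BM,IJ1,IJ2,MZ,HIZ} rest, is no longer available \cite{Zi}.

\subsection{Main results}
Throughout, $\tau=1+t$.

\begin{theorem}\label{thm1}
Assume \textup{(A1)} and \textup{(A2)}. There are $c,C,\eps_0>0$, depending only on $b$ and $\lambda$, with the following property. If \eqref{data} holds with $0<\eps\le\eps_0$, then \eqref{euler} has a unique solution on $[0,T_\eps]$, $T_\eps=e^{c/\eps}$, and on $[0,T_\eps]\times\T\times[0,\infty)$
\begin{equation}\label{rates}
\tau^2\big(|u^y|+|\p_xu^y|\big)+\tau|\p_xu^x|+|\omega|+|\p_x\omega|+\tau^{-1}|\p_y\omega|\le C\eps .
\end{equation}
Moreover $|u^x(t,x,y)-u_*(y)|\le C\eps/\tau$, where $u_*=\av{u^x}(T_\eps,\cdot)$.
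\end{theorem}

In the linearized problem the wall vorticity does not change. To describe its nonlinear evolution, let $\Theta(s,x)$ solve
\begin{equation}\label{PJ}
\p_s\Theta+(\p_x^{-1}\wt\Theta)\,\p_x\Theta=0,\qquad\Theta(0)=\theta_0,
\end{equation}
where $\p_x^{-1}$ is the primitive with zero mean. This is a member of the generalized Proudman--Johnson family, see \cite{SS}. Its characteristics satisfy $\p_s\log\p_\alpha X=\theta_0(\alpha)-\av\Theta$ and $\av{\p_\alpha X}=1$. The solution is therefore global, and
\begin{equation}\label{explicit}
\Theta(s,X(s,\alpha))=\theta_0(\alpha),\qquad
\p_\alpha X=\frac{e^{s\theta_0(\alpha)}}{\av{e^{s\theta_0}}},\qquad
\av{\Theta(s)}=\frac{\av{\theta_0e^{s\theta_0}}}{\av{e^{s\theta_0}}}.
\end{equation}

\begin{theorem}\label{thm2}
Let $\beta=b'(0)$. Under the assumptions of Theorem \ref{thm1}, the following statements hold.
\begin{enumerate}
\item For $0\le t\le T_\eps$ and $x\in\T$,
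\[
\big|\omega(t,x,0)-\Theta(\beta^{-1}\log\tau,x)\big|\lesssim\eps^{4/3}.
\]
\item For $0\le t\le T_\eps$ and $0<y\le\eps$,
\[
\av\omega(t,y)=\frac{\av{\theta_0\,r^{\theta_0/\beta}}}{\av{r^{\theta_0/\beta}}}+O(\eps^{4/3}),\qquad r=\min(\tau,1/y).
\]
\item Let $\omega_0=\eps\omega_*$, where $\omega_*$ is fixed and $\omega_*(\cdot,0)$ is not constant. For $M\ge C$, let $T_M(\eps)$ be the supremum of the times up to which a solution exists and satisfies \eqref{rates} with $M$ in place of $C$. Then
\[
0<\liminf_{\eps\to0}\eps\log T_M(\eps)\le\limsup_{\eps\to0}\eps\log T_M(\eps)<\infty .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
By \eqref{explicit}, the arcs of the wall that carry the largest vorticity expand and the others contract. When $\log t\sim1/\eps$ this changes $\omega$ at leading order. Part (2) says that the mean flow at height $y$ records the state of the wall at time $1/y$.
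\end{remark}

\begin{remark}
Theorem \ref{thm1} is not global in time, and by part (3) it cannot be. Part (3) concerns the bounds \eqref{rates} taken together, including the one on $\p_x\omega$. We do not decide whether the velocity converges after the exponential time scale. Our proof also uses that there is only one wall.
\end{remark}

The proof measures regularity with $\p_x$ and the scaling field $S=t\p_t-v\p_v$, where $v\approx b(y)$. The field $S$ annihilates both the interior phase $x-tv$ and the wall phase $x$, so the two profiles never have to be separated. We let the radius of analyticity decrease like $\eps\log t$. This pays for the loss of exactly one derivative in terms of size $\eps/t$. Two steps reduce the equation to such terms. The first is a vertical coordinate that follows the recent displacement of the fluid, which removes the large factor $\p_y\omega\sim\eps t$ responsible for echoes. The second is Lemma \ref{key}, which trades one power of $t$ for one derivative without a logarithmic loss.

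Several ingredients are adapted from earlier work. The coordinate combines the mean-flow coordinate of \cite{BM} with the semi-Lagrangian coordinates of hydrostatic flow \cite{Za,Br}, and plays the role of Alinhac's good unknown \cite{Al}. The gain from a decreasing radius is used as in \cite{Ch}, Fourier transforms of measures as in \cite{DR}, the field $\p_v+t\p_x$ as in \cite{WZZhu}, and a Volterra equation as in \cite{MV}.

\section{Preliminary}

\subsection{Change of variables}
Let $B(v)=b'(b^{-1}(v))$ and $J=1/B$. By (A1), $\operatorname{Re}b'$ is bounded below in a thinner sector. Hence $b^{-1},B,J$ are holomorphic in some $\Sigma_{\lambda'}$, and the derivatives of $B$ and $J$ decay exponentially there. Set
\[
D=\p_t+v\p_x,\qquad\{F,G\}=F_xG_v-F_vG_x .
\]
Our unknown is a quadruple $\Phi=(m,\phi,\eta,\wt V)$ of real functions of $(t,x,v)$, with $\av\eta=\av{\wt V}=0$ and with $\phi=\wt V=0$ at $v=0$. It determines
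\begin{equation}\label{aux}
\begin{gathered}
\Gamma=-\int_0^v\av m\,dv',\qquad\zeta=J(\phi-\Gamma),\qquad g=m-B'\zeta,\qquad w=2\phi/\tau,\\
q=\phi+\eta-\av{\zeta_x\wt V},\qquad V=\wt V+\av{\zeta_xq},
\end{gathered}
\end{equation}
and the nonlinear terms
\begin{equation}\label{nonlin}
\begin{aligned}
F_1&=\{\zeta,q\},&\qquad R&=B'\av V-qm_x-q_xg-(wg)_v,\\
F_2&=\{\zeta,V\},& Q&=B\av V-q\phi_x-wB\zeta_v+\av{wg}.
\end{aligned}
\end{equation}
We shall solve
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
Dm=B'\wt V+R,& m(0)=m_0:=J\,\omega_0(x,b^{-1}(v)),\\
(D+2/\tau)\phi=B\wt V+Q,\quad&\phi(0)=\phi_0:=-\int_0^v\av{m_0}\,dv',\\
\wt V_v+J\eta_x=\wt F_1,& J\wt V_x-\eta_v=\wt m+\wt F_2 .
\end{array}\right.
\end{equation}

\begin{proposition}\label{equiv}
Suppose that \eqref{aux}--\eqref{sys} hold, that all terms in them are continuous, and that $|\zeta_v|\le J/2$. Put $y=h(t,x,v):=b^{-1}(v)+\zeta$ and $U=v+q$. As a function of $(t,x,y)$, the field $(U,V)$ is divergence free, and $V=\av U=0$ at $y=0$. Its vorticity is $\Omega=g/h_v-B$, and
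\[
\p_t\Omega+\p_x(U\Omega)+\p_y(V\Omega)=0,\qquad\Omega(0)=\omega_0-b'.
\]
\end{proposition}

\begin{proof}
Averaging the equation for $m$ and using $\av V=-\av{\zeta q_x}$, we get
\begin{equation}\label{meanm}
\p_t\av m=-\p_v\av{wg},\qquad\p_t\Gamma=\av{wg}.
\end{equation}
The equation for $\phi=B\zeta+\Gamma$ then becomes
\begin{equation}\label{kin}
h_t+Uh_x+wh_v=V,\qquad\zeta(0)=0.
\end{equation}
Thus $h$ is $C^1$, and the change of variables maps the space-time field $(1,U,w)$ to $(1,U,V)$.

We have $q-B\zeta=\eta+\Gamma-\av{\zeta_xV}$ and $\p_v\av{\zeta_xF}=\av{\{\zeta,F\}}$. So the last line of \eqref{sys} extends to the zero mode:
\[
V_v+J(q-B\zeta)_x=\{\zeta,q\},\qquad JV_x-(q-B\zeta)_v=m+\{\zeta,V\}.
\]
These identities can be rewritten as
\[
V_v+h_vU_x-h_xU_v=0,\qquad h_vV_x-h_xV_v-U_v=g-Bh_v .
\]
Their left sides are $h_v$ times the divergence and the curl of $(U,V)$.

Let $\mathcal DF=F_t+(UF)_x+(wF)_v$. The first identity and \eqref{kin} give $\mathcal Dh_v=0$ in distributions, hence $\mathcal D(Bh_v)=B'wh_v$. The equation for $m$ states that $\mathcal Dm=B'V+B'\zeta q_x+(wB'\zeta)_v$. Therefore
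\[
\mathcal Dg=B'(V-\zeta_t-U\zeta_x)=B'wh_v .
\]
So $\mathcal D(\Omega h_v)=0$, which is the asserted conservation law. The boundary and initial values follow from \eqref{aux} and \eqref{sys}.
\end{proof}

\subsection{The Wiener algebra}
Let $A$ be the space of functions $F(v)=\int e^{i\xi v}d\nu(\xi)$ on $[0,\infty)$, with $\nu$ a finite measure. Its norm $\|F\|$ is the infimum of $|\nu|(\R)$. It is a Banach algebra, and its norm is dilation invariant and dominates $\sup|F|$. We also have
\begin{equation}\label{A}
\begin{gathered}
\|e^{-sv}\|\le1\quad(\operatorname{Re}s\ge0),\qquad\|F\|^2\lesssim\|F\|_{L^2}\|F'\|_{L^2},\\
\|F/v\|\le\|F'\|\quad\text{if }F(0)=0.
\end{gathered}
\end{equation}
These follow from the Poisson kernel, from even extension, and from $F/v=\int_0^1F'(av)\,da$. Integrals of $A$-valued functions are taken pointwise in $v$. The unit ball of $A$ is closed under convergence in distributions, so Minkowski's inequality applies.

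On the mode $k$ we have $D=\p_t+ikv$. Let $I=[t_0,t_1]$, let $\mu(t)>0$ be smooth and nonincreasing, and define
\begin{gather*}
(F)_{I,\mu}=\int_I\mu\|F\|\,dt,\qquad[F]_{I,\mu}=\mu(t_0)\|F(t_0)\|+(DF)_{I,\mu},\\
\dn F_{I,\mu}=[F_v]_{I,\mu}+|k|[F]_{I,\mu}+|k|(F)_{I,\mu}.
\end{gather*}
We omit $\mu$ when $\mu=1$, and $I$ when it is clear. Duhamel's formula is
\begin{equation}\label{duh}
F(t)=e^{-ik(t-t_0)v}F(t_0)+\int_{t_0}^te^{-ik(t-t')v}DF(t')\,dt' .
\end{equation}
Each weighted quantity equals $\mu(t_1)$ times its unweighted value on $I$, plus the integral of its unweighted values on $[t_0,t]$ against $|\mu'(t)|\,dt$. Hence \emph{a linear inequality that holds without weights on all the intervals $[t_0,t]$ also holds with weights}. In particular,
\begin{equation}\label{CK}
\sup_I\mu\|F\|+\int_I|\mu'|\,\|F\|\,dt\le2[F]_{I,\mu}.
\end{equation}
If $F$ vanishes at $v=0$, then \eqref{A} and $\p_vD=D\p_v+ik$ give
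\begin{equation}\label{hardy}
[F/v]\le[F_v]+|k|(F).
\end{equation}

\subsection{Weighted analytic norms}
The field $S=t\p_t-v\p_v$ generates the rescaling $F\mapsto F(e^\ell t,x,e^{-\ell}v)$. It commutes with $tD$, and
\begin{equation}\label{comm}
\begin{gathered}
DS=(S+1)D,\qquad S\p_v=\p_v(S+1),\qquad Sv^{-1}=v^{-1}(S+1),\\
v(\p_v+t\p_x)=tD-S .
\end{gathered}
\end{equation}
Let $\rho_0\in(0,1)$ be a small constant depending only on $b,\lambda$, and let $0<\sigma\le\rho_0/4$. \emph{All implicit constants are independent of $\sigma$.} Put $j_*=\lfloor\rho_0/(4\sigma)\rfloor$ and $T_*=2^{j_*}$. We divide $[0,T_*]$ into $I_0=[0,1]$ and $I_j=[2^{j-1},2^j]$, $1\le j\le j_*$. For $n\ge0$ and $k\in\mathbb Z$ set
\begin{gather*}
\rho(t)=\rho_0-\sigma\log\tau\ge\rho_0/2,\qquad\mu_{n,k}(t)=\frac{\rho^ne^{\rho|k|}}{n!},\\
\Lambda=1+n+|k|,\qquad\vartheta=\min(1,\sigma\Lambda).
\end{gather*}
For a weight $W=W(\Lambda)\geq0$ let
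\[
[F]_{j,W}=\sum_{n,k}W(\Lambda)\,[S^nF_k]_{I_j,\mu_{n,k}},
\]
and define $(F)_{j,W}$ and $\dn F_{j,W}$ in the same way. For $r\in\{0,1,2\}$ let
\begin{align*}
\|F\|_{X_r}&=\max_j[F]_{j,\Lambda^r}+\sum_j[F]_{j,\Lambda^r\vartheta},&\|F\|_{Y_r^*}&=\sum_j(F)_{j,\Lambda^r},\\
\|F\|_{Y_r}&=\max_j(F)_{j,\Lambda^r}+\sum_j(F)_{j,\Lambda^r\vartheta},&\|F\|_{\rm in}&=\sum_{n,k}\Lambda^2\mu_{n,k}(0)\|(v\p_v)^nF_k\|.
\end{align*}
For $F\in X_r$ we require each $S^nF_k$ to satisfy \eqref{duh} on all of $[0,T_*]$. Its initial value is then $(-v\p_v)^nF_k(0)$. These are Banach spaces, and the elements of $X_r$ are bounded and continuous.

We use the following \emph{commutation rule}. Suppose that $W(\Lambda+l)\lesssim(1+l)^4W(\Lambda)$ for $l\ge0$, as is the case for all our weights. Suppose also that
\begin{equation}\label{rule}
S^nF_k=\sum_{l=0}^n\binom nlP_lS^{n-l}G_k,
\end{equation}
where $P_l$ obeys an estimate between the above seminorms with constant $O(l!\,r_0^{-l})$. Since $\binom nl\mu_{n,k}\le\rho_0^l\mu_{n-l,k}/l!$, that estimate passes to the sums over $n,k$ with weight $W$ if $\rho_0\le r_0/2$. The terms with $l\ge1$ then carry a factor $O(\rho_0)$.

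For instance, replacing $S$ by $S\pm1$ gives equivalent norms. Multiplication by $\tau^a$ costs $O(2^{aj})$ on $I_j$. Multiplication by $t/\tau$, by $B$, $J$ and their derivatives, or by $vB'$, $vJ'$, $vB''$ is bounded. The bounds on $P_l$ come from Cauchy's estimate in $\ell$ and \eqref{A}.

In the same way, \eqref{data} gives
\begin{equation}\label{datanorm}
\|m_0\|_{\rm in}+\|\phi_0\|_{\rm in}\lesssim\eps
\end{equation}
if $\rho_0$ is small. Indeed, for small complex $\ell$ the function $m_{0,k}(e^{-\ell}\cdot)$ is $O(\eps e^{-\lambda|k|})$ in $H^1$, and $\phi_0(e^{-\ell}\cdot)$ is a constant of size $O(\eps)$ plus a function of size $O(\eps)$ in $H^1$.

\begin{lemma}\label{calc}
The following estimates hold whenever the indices lie in $\{0,1,2\}$.
\begin{itemize}
\item[(i)] $\|FG\|_{X_r}\lesssim\|F\|_{X_r}\|G\|_{X_r}$ and $\|FG\|_{Y_r}\lesssim\|F\|_{X_r}\|G\|_{Y_r}$.
\item[(ii)] $\|F_x\|_{X_{r-1}}+\|SF\|_{X_{r-1}}+\|DF\|_{Y_r}+\|F/\tau\|_{Y_r}\lesssim\|F\|_{X_r}$.
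\item[(iii)] $\|F/\tau\|_{Y_{r+1}}\lesssim\|F/\tau\|_{Y^*_{r+1}}\lesssim\sigma^{-1}\|F\|_{X_r}$.
\item[(iv)] $\|F\|_{X_r}\lesssim\|F(0)\|_{\rm in}+\|DF\|_{Y_r^*}$.
\item[(v)] $\|\tau^aF\|_{X_1}\lesssim\|F(0)\|_{\rm in}+\|\tau^a(D+2/\tau)F\|_{Y_1}$ for $a\in\{0,1\}$.
\item[(vi)] $\|F/v\|_{X_1}\lesssim\|F_v\|_{X_1}+\|\tau F_x\|_{X_1}$ if $F$ vanishes at $v=0$.
\end{itemize}
\end{lemma}
The proof is in Appendix \ref{app}.

\section{The limiting absorption principle}

In this section $k\ne0$, and constants are uniform in $k$ unless stated otherwise. For $\iota\in\{0,1\}$ and small $\ell\in\mathbb C$, define
\[
\LL^\iota_\ell=\p_vB_\ell\p_v-k^2J_\ell-\iota\frac{B_\ell'}v,\qquad B_\ell=e^{2\ell}B(e^{-\ell}v),\quad J_\ell=J(e^{-\ell}v).
\]
Up to a factor $J$, the operator $\LL^0_0$ is the Laplacian and $\LL^1_0$ is the Rayleigh operator at the speed of the wall. The rescaling generated by $S$ conjugates $\LL_0^\iota$ to $\LL_\ell^\iota$.

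Give $H^1_0(0,\infty)$ the norm $\|\psi'\|_{L^2}+|k|\|\psi\|_{L^2}$, and let $H_k^{-1}$ be its dual. There is $r_0>0$ such that $\LL_\ell^\iota:H_0^1\to H_k^{-1}$ has a uniformly bounded inverse for $|\ell|\le2r_0$. To see this, note that $-\LL_0^0$ is coercive. By Hardy's inequality, multiplication by $B'/v$ is compact from $H_0^1$ to $H_k^{-1}$, with norm $O(1/|k|)$. A nonzero $\psi\in\ker\LL^1_0$ would give an eigenfunction $b''\psi/b$ of $L_{|k|}$, which (A2) excludes. This proves the claim for $\ell=0$, and small $\ell$ follows by perturbation. From the equation we also get $\|(\LL_\ell^\iota)^{-1}f\|_{H^2}\lesssim\|f\|_{L^2}$.

Homogeneous solutions of polynomial growth decay exponentially. Hence $\LL^\iota_\ell\psi=f$ has at most one $C^1$ solution of polynomial growth with $\psi(0)=0$. We denote it by $\G_\ell^\iota f$. Below, $\G$ and $\LL$ stand for any of these operators.

\begin{lemma}\label{atom}
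Let $\operatorname{Re}s\ge0$, $d=|s|+|k|$ and $E_s=\G e^{-sv}$. Then $\|E_s\|\lesssim d^{-2}$ and $\|\p_vE_s\|\lesssim d^{-1}$. Consequently, for $F\in A$,
\begin{equation}\label{CZ}
k^2\|\G F\|+|k|\|\p_v\G F\|+|k|\|\G\p_vF\|+\|\p_v\G\p_vF\|\lesssim\|F\|.
\end{equation}
\end{lemma}

\begin{proof}
Assume first that $s\in i\R$ or that $|s|/|k|$ is large. Then $a=(B_\ell s^2-k^2J_\ell)^{-1}$ is $O(d^{-2})$, and its derivatives are $O(d^{-2}e^{-cv})$. The function $z=\exp(-|k|b^{-1}(e^{-\ell}v))$ solves $\LL^0_\ell z=0$, and \eqref{A} gives $\|z\|\lesssim1$, $\|z'\|\lesssim|k|$. Thus $\psi_1=ae^{-sv}-a(0)z$ satisfies the claimed bounds and vanishes at $0$. Its error is
\[
f=\LL\psi_1-e^{-sv}=a_1e^{-sv}-\iota B_\ell'\psi_1/v,\qquad a_1=(B_\ell a')'-s(2B_\ell a'+B_\ell'a).
\]
Since $\|a_1\|_{H^1}\lesssim d^{-1}$, we have $\|f\|_{L^2}\lesssim d^{-1}$. We also have $\|f\|_{H_k^{-1}}\lesssim d^{-2}$. For the first term this is immediate if $|s|\le|k|$, and follows from one integration by parts otherwise. For the second term we apply Hardy's inequality to the test function. Hence
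\begin{equation}\label{decomp}
E_s=ae^{-sv}-a(0)z+\psi_2,\qquad\|\psi_2\|_{H^1}\lesssim d^{-2},\quad\|\psi_2\|_{H^2}\lesssim d^{-1},
\end{equation}
and \eqref{A} gives the bounds on $E_s$. Superposition over $s\in i\R$ yields \eqref{CZ}. In the remaining case $|s|\lesssim|k|$, apply \eqref{CZ} to $F=e^{-sv}$.
\end{proof}

\begin{lemma}\label{st}
For every interval $I$ and every $\kappa\ge0$,
\begin{align}
\dn{\G(e^{-\kappa v}F)}&\lesssim(\kappa+|k|)^{-1}[F],\label{a}\\
\dn{\G\p_v(e^{-\kappa v}F)}&\lesssim\log\Big(2+\frac{|k||I|}{\kappa+|k|}\Big)[F].\label{b}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{duh} and superposition, it is enough to take $F=e^{i(\xi-kt)v}$ on subintervals of $I$. The extra term that arises when $D$ falls on the upper limit in \eqref{duh} is bounded by Lemma \ref{atom}.

Let $s=\kappa+i(kt-\xi)$, so that $d\sim\kappa+|k|+|kt-\xi|$ and $De^{-sv}=0$. Commuting $D$ with $\LL$ gives
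\[
DE_s=ik\,\G\big(2\p_v(B_\ell E_s)-B_\ell'E_s\big).
\]
By \eqref{CZ}, $|k|\|DE_s\|+\|D\p_vE_s\|\lesssim|k|\|E_s\|$. Lemma \ref{atom} now gives
\[
\dn{E_s}\lesssim\sup_Id^{-1}+\int_I|k|d^{-2}dt\lesssim(\kappa+|k|)^{-1}.
\]
Since $\G\p_ve^{-sv}=-sE_s$ and $\p_ts=ik$, the same bounds give $\dn{sE_s}\lesssim1+\int_I|k|d^{-1}dt$. This is \eqref{b}.
\end{proof}

The operators $\G^\iota_\ell$ are holomorphic in $\ell$. So $\p_\ell^l\G_\ell^\iota|_{\ell=0}$ obeys every estimate that we prove for $\G$, with an extra factor $l!\,r_0^{-l}$.

We shall use the Paley--Wiener theorem for operator-valued kernels \cite[Theorem 0.7]{Pr}. Let $X$ be a Banach space and $K\in L^1(0,\infty;\mathcal B(X))$. Suppose that $1-\int_0^\infty e^{-zt}K(t)\,dt$ is invertible for all $\operatorname{Re}z\ge0$. Then the solution of the Volterra equation $\psi=f+K*\psi$ satisfies $\|\psi\|_{L^1(0,\infty;X)}\lesssim\|f\|_{L^1(0,\infty;X)}$.

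\begin{proposition}\label{lap}
On every interval $[0,t_1]$, the solution of $Dm=ikB'\G_0^0m+f$ satisfies $[m]\lesssim\|m(0)\|+(f)$.
\end{proposition}

\begin{proof}
The solution exists by \eqref{CZ} and iteration of \eqref{duh}. Write $\G=\G^0_0$. By \eqref{a}, $(ikB'\G m)\lesssim|k|^{-1}[m]$, which settles large $|k|$. We may therefore fix $k$ and let constants depend on it. By conjugation we may take $k>0$, and by Duhamel's principle $f=0$. It then suffices to show that $\psi=\G m$ satisfies $\int_0^\infty\|\psi\|\,dt\lesssim\|m(0)\|$.

{\bf Step 1: a Volterra equation.} Let $P(t)F=\G(e^{-iktv}F)$ and $K(t)=ikP(t)B'$. Then $\psi=\psi^0+K*\psi$, where $\psi^0(t)=P(t)m(0)$.

Define the Banach algebra $A_\alpha$ like $A$, but with the one-sided weight $(1+\xi_+)^\alpha$ on the measure. Then $H^{7/4}(0,\infty)\subset A_{6/5}$. Interpolating in \eqref{decomp}, we get for $0\le\alpha\le6/5$
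\[
\|\G e^{i\xi v}\|_{A_\alpha}\lesssim(1+\xi_+)^\alpha(1+|\xi|)^{-2}+(1+|\xi|)^{-5/4}.
\]
We replace $\xi$ by $\xi-kt$. Integration in $t$ gives
\[
\int_0^\infty\|P(t)F\|_{A_{1/5}}dt\lesssim\|F\|,\qquad\int_0^\infty\|P(t)F\|_{A_{6/5}}dt\lesssim\|F\|_{A_{1/5}}.
\]
Separating the cases $\xi\ge kt/2$ and $\xi<kt/2$ gives $\|P(t)\|_{\mathcal B(X)}\lesssim\tau^{-6/5}$ for $X=A_{6/5}$.

Thus $K*\psi^0$ has norm $O(\|m(0)\|)$ in $L^1(0,\infty;X)$, and $K$ is integrable in operator norm. It is norm continuous, because $t\mapsto e^{-iktv}B'$ is continuous in $H^2$. Each $K(t)$ is compact, because it maps $L^\infty$ boundedly into $e^{-cv}H^2$. We apply the Paley--Wiener theorem to the equation for $\psi-\psi^0$. By the Fredholm alternative, it remains to prove that $1-\widehat K(c)$ is injective for $\operatorname{Im}c\ge0$, where $\widehat K(c)=\int_0^\infty e^{ikct}K(t)\,dt$.

{\bf Step 2: injectivity.} Let $\varphi=\widehat K(c)\varphi$ with $\varphi\in X$. If $c\notin[0,\infty)$, then $\varphi=\G(B'\varphi/(v-c))$. In the variable $y$, the function $b''\varphi/(b-c)$ belongs to $L^2$ and to $\ker(L_k-c)$. By (A2) it vanishes, and so does $\varphi$.

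Now let $c\ge0$. We have $\|K(t)\varphi\|_{L^\infty}\lesssim\tau^{-6/5}$ and $\|\p_vK(t)\varphi\|_{L^\infty}\lesssim1$. By interpolation $\varphi$ is H\"older continuous with exponent $1/10$. Hence the functions $f_\delta=B'\varphi/(v-c-i\delta)$ stay bounded in $H^{-1}$ as $\delta\downarrow0$, and $\G f_\delta\to\varphi$ weakly in $H^1_0$. It follows that $\int f_\delta\overline\varphi\,dv$ tends to a real number. If $c>0$, taking imaginary parts gives $B'(c)|\varphi(c)|^2=0$. If $c=0$, then $\varphi(c)=0$ already. In both cases Hardy's inequality gives $B'\varphi/(v-c)\in L^2$, and we conclude as before.
\end{proof}

\section{Damping estimates up to the wall}

\subsection{The elliptic estimate}
The next lemma gains a power of $t$ using only $S$ and $D$. The logarithm multiplies only $tDf$, which in our application will be quadratic up to a term that can be absorbed.

\begin{lemma}\label{key}
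Let $k\ne0$, $T\ge1$, $\Lambda\ge1$ and $N=tDf$. On any interval $[T,t_1]\subset[T,2T]$,
\[
T\dn{\G(ikf)}\lesssim\Lambda[f]+[Sf]+\Lambda^{-1}\big([S^2f]+[SN]\big)+\log(2+T/\Lambda)[N].
\]
\end{lemma}

\begin{proof}
Put $\gamma=ikt$ and $Z=\p_v+\gamma$, so that $vZ=tD-S$. Multiplication by $t^{\pm1}$ commutes with $\G$ and costs $O(T^{\pm1})$. It therefore suffices to bound $\dn{\G(\gamma f)}$.

We cut off at height $1/p$, where $p=|k|T/\Lambda$, using $\chi=(1-e^{-pv})^2$. With $\varsigma=1$ on $[0,p]$ and $\varsigma=-1$ on $(p,2p]$, we have
\begin{equation}\label{chi}
\begin{aligned}
\chi'&=2p(e^{-pv}-e^{-2pv}),&\frac\chi v&=\int_0^{2p}\varsigma e^{-\kappa v}d\kappa,\\
\Big(\frac\chi v\Big)'&=-\int_0^{2p}\kappa\varsigma e^{-\kappa v}d\kappa,\qquad&\frac\chi{v^2}&=\int_0^{2p}\min(\kappa,2p-\kappa)e^{-\kappa v}d\kappa .
\end{aligned}
\end{equation}
Let $H=Z(\chi f)=\chi'f+(\chi/v)(N-Sf)$. Then
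\begin{equation}\label{split}
\gamma f=\gamma(1-\chi)f-\gamma^{-1}\p_vH+\gamma^{-1}\p_v^2(\chi f)+H .
\end{equation}
We apply $\G$ to these four terms, and write $M=[f]+[Sf]+[N]$.

{\bf Step 1.} Since $1-\chi=2e^{-pv}-e^{-2pv}$, \eqref{a} bounds the contribution of the first term by $|k|Tp^{-1}[f]=\Lambda[f]$.

{\bf Step 2.} By \eqref{b}, \eqref{chi} and $p\le|k|T$, every $F$ satisfies
\begin{equation}\label{dv}
\dn{\gamma^{-1}\G\p_v(\chi'F)}+\dn{\gamma^{-1}\G\p_v(\chi F/v)}\lesssim\frac{[F]}{|k|T}\int_0^{2p}\log\Big(2+\frac{|k|T}\kappa\Big)d\kappa\lesssim[F].
\end{equation}
So the second term contributes $O(M)$.

{\bf Step 3.} The function $F=\chi f/B_\ell$ vanishes at $v=0$, and
\[
\G\p_v^2(\chi f)=F+\G\big(\p_v(B_\ell'F)+k^2J_\ell F+\iota B_\ell'F/v\big).
\]
Since $\gamma^{-1}\p_v(\chi f)=\gamma^{-1}H-\chi f$ and $[H]\lesssim pM$, we have $\dn{\gamma^{-1}F}\lesssim M$. By \eqref{a}, \eqref{b} and \eqref{chi}, the other terms contribute at most a constant times $(|k|T)^{-1}(|k|+\log(2+T))[f]\lesssim[f]$.

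{\bf Step 4.} For the last term of \eqref{split}, \eqref{a} and \eqref{chi} give
\[
\dn{\G(\chi'f)}\lesssim[f],\qquad\dn{\G(\chi N/v)}\lesssim[N]\int_0^{2p}\frac{d\kappa}{\kappa+|k|}=\log\Big(1+\frac{2T}\Lambda\Big)[N].
\]
In the part containing $Sf$ we use $1=\gamma^{-1}(Z-\p_v)$ once more:
\[
\frac\chi vSf=\gamma^{-1}\Big(\Big(\frac\chi v\Big)'Sf+\frac\chi{v^2}(SN-S^2f)\Big)-\gamma^{-1}\p_v\Big(\frac\chi vSf\Big).
\]
The last term is covered by \eqref{dv}. By \eqref{a} and \eqref{chi}, the others contribute at most a constant times
\[
\frac{[Sf]+[SN]+[S^2f]}{|k|T}\int_0^{2p}\frac{\kappa\,d\kappa}{\kappa+|k|}\le\frac2\Lambda\big([Sf]+[SN]+[S^2f]\big).\qedhere
\]
\end{proof}

\subsection{The linear system}
We measure $\Phi=(m,\phi,\eta,\wt V)$ by
\[
\tn\Phi=\|m\|_{X_2}+\big\|(\tau Dm,\ \tau\phi,\ \tau\phi_x,\ \phi_v,\ \tau\eta_x,\ \eta_v,\ \tau\wt V_x,\ \tau\wt V_v)\big\|_{X_1}+\|\tau\wt V_x\|_{Y_1}.
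\]

\begin{proposition}\label{lin}
Regard $R$, $F=(F_1,F_2)$ and $Q$ in \eqref{sys} as given, with $Q=0$ at $v=0$. If
\[
\mathcal E:=\|m_0\|_{\rm in}+\|\phi_0\|_{\rm in}+\sigma^{-1}\|(\tau R,\tau F)\|_{X_1}+\|(\tau Q,\tau Q_x,Q_v)\|_{Y_1}
\]
is finite, then \eqref{sys} has a unique solution, and $\tn\Phi\lesssim\mathcal E$.
\end{proposition}

\begin{proof}
We write $\G^\iota=\G^\iota_0$, acting mode by mode. Eliminating $\eta$ gives
\begin{equation}\label{V0}
\wt V=\G^0\big(m_x+\p_v(B\wt F_1)+\p_xF_2\big),\qquad\eta_x=B(\wt F_1-\wt V_v).
\end{equation}
So $m$ is determined by Proposition \ref{lap}, and then so are $\wt V,\eta,\phi$. Their $S$-derivatives exist and are obtained by differentiating the rescaled equations in $\ell$.

{\bf Step 1: the estimate for $m$.} We have $Dm=B'\G^0m_x+R_1$, where $R_1=R+B'\G^0(\p_v(B\wt F_1)+\p_xF_2)$. By \eqref{CZ}, the commutation rule and Lemma \ref{calc}(iii), $\|R_1\|_{Y_2^*}\lesssim\mathcal E$. For $k\ne0$,
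\[
DS^nm_k=\sum_{l=0}^n\binom nlP_lS^{n-l}m_k+(S+1)^nR_{1,k},\qquad P_l=\p_\ell^l(ikB_\ell'\G_\ell^0)\big|_{\ell=0}.
\]
For $k=0$ the sum is absent. By \eqref{a}, $(P_lG)\lesssim l!\,r_0^{-l}[G]$ on every interval $[0,t_1]$.

Apply Proposition \ref{lap} on $[0,T_*]$ with the weight $\mu_{n,k}$, multiply by $\Lambda^2$, and sum over $n,|k|\le n_0$. The terms with $l\ge1$ carry a factor $O(\rho_0)$. We fix $\rho_0$ so small that they can be absorbed. Letting $n_0\to\infty$ gives $\|Dm\|_{Y_2^*}\lesssim\mathcal E$. By Lemma \ref{calc}(iv), $\|m\|_{X_2}\lesssim\mathcal E$.

{\bf Step 2: the estimate for $\wt V$.} Fix $j$ and $W\in\{\Lambda,\Lambda\vartheta\}$. Put $T=|I_j|$, $\Lambda_T=\min(\Lambda,T)$ and
\[
\mathcal E_j=[m]_{j,\Lambda W}+\sigma^{-1}[(\tau R,\tau F)]_{j,W}.
\]
We claim that
\begin{equation}\label{claim}
T\dn{\wt V}_{j,W}\lesssim\mathcal E_j .
\end{equation}
Note that $\log(2+T)\lesssim\sigma^{-1}$. Lemma \ref{st} with $\kappa=0$, applied to \eqref{V0}, gives
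\begin{equation}\label{rough}
\dn{\wt V}_{j,\Lambda_TW}\lesssim\mathcal E_j .
\end{equation}
This shows that the left side of \eqref{claim} is finite. It also bounds the terms with $\Lambda\ge T$, and in particular settles $j=0$.

For $\Lambda<T$, put $\psi=\p_x^{-1}\wt V$ and $f=\wt m-B'\psi/v$. Then \eqref{V0} and the equation for $m$ become
\[
\wt V=\G^1\big(f_x+\p_v(B\wt F_1)+\p_xF_2\big),\qquad N:=tDf=t\wt R-B'\Big(\frac{S\psi}v+\psi_v\Big).
\]
Apply Lemma \ref{key} to $S^nf_k$ with $\Lambda=1+n+|k|$, and Lemma \ref{st} to the terms containing $F$. Since $\mu_{n,k}\lesssim\Lambda\mu_{n+1,k}\lesssim\Lambda^2\mu_{n+2,k}$, the commutation rule and \eqref{rough} give
\[
T\dn{\wt V}_{j,W}\lesssim\mathcal E_j+[f]_{j,\Lambda_TW}+[N]_{j,W_1},\qquad W_1=W\log(2+T/\Lambda)\mathbf 1_{\Lambda\le T+1}.
\]
By \eqref{hardy} and \eqref{rough}, $[f]_{j,\Lambda_TW}\lesssim\mathcal E_j$. By \eqref{hardy} again,
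\[
[N]_{j,W_1}\lesssim\mathcal E_j+\dn{\wt V}_{j,W_2},\qquad W_2=\Lambda_TW\log(2+T/\Lambda).
\]
For every $\delta>0$ we have $W_2\le\delta TW+C_\delta\Lambda_TW$. Choosing $\delta$ small and using \eqref{rough}, we obtain \eqref{claim}.

We take the maximum over $j$ when $W=\Lambda$, and the sum when $W=\Lambda\vartheta$. This bounds the three norms of $\wt V$ in $\tn\Phi$ by $O(\mathcal E)$. The bounds for $\tau Dm$, $\tau\eta_x$ and $\eta_v$ can then be read off from \eqref{sys}.

{\bf Step 3: the estimate for $\phi$.} Lemma \ref{calc}(v) with $a=1$ bounds $\tau\phi$ and $\tau\phi_x$, because $\|\tau\wt V_x\|_{Y_1}\lesssim\mathcal E$. Finally,
\[
(D+2/\tau)\phi_v=(B\wt V)_v+Q_v-\phi_x,\qquad\phi_v(0)=-\av{m_0}.
\]
The right side is $O(\mathcal E)$ in $Y_1$ by Lemma \ref{calc}(ii). So part (v) with $a=0$ bounds $\phi_v$.
\end{proof}

\section{Proof of the main theorems}

\subsection{The nonlinear terms}

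\begin{lemma}\label{NL}
If $\tn\Phi\le1$, the terms \eqref{nonlin} satisfy $Q|_{v=0}=0$ and
\[
\|(\tau R,\tau F_1,\tau F_2)\|_{X_1}+\sigma\|(\tau Q,\tau Q_x,Q_v)\|_{Y_1}\lesssim\tn\Phi^2 .
\]
For two such $\Phi,\Phi'$, the differences obey the same estimate with right side $(\tn\Phi+\tn{\Phi'})\tn{\Phi-\Phi'}$.
\end{lemma}

\begin{proof}
We use Lemma \ref{calc} throughout. By (vi), $\phi/v$ and $\Gamma/v$ are $O(\tn\Phi)$ in $X_1$. We have
\begin{gather*}
\zeta_x=J\phi_x,\qquad\zeta_v=J(\phi_v+\av m)+J'(\phi-\Gamma),\\
q_v=\phi_v+\eta_v-\av{\{\zeta,\wt V\}},\qquad\av V_v=\av{\{\zeta,q\}}.
\end{gather*}
Hence each of the functions
\[
m_x,\ \ Sm,\ \ tDm,\ \ \tau\zeta_x,\ \ \zeta_v,\ \ B'\zeta,\ \ B''\zeta,\ \ g,\ \ \tau q,\ \ \tau q_x,\ \ q_v,\ \ \tau V_x,\ \ \tau V_v
\]
is $O(\tn\Phi)$ in $X_1$, while $\tau^2\av V$ and $\tau\av V_v$ are $O(\tn\Phi^2)$. This bounds $\tau F_1$, $\tau F_2$ and $\tau^2Q$ in $X_1$. By (ii) and (iii), it also gives the estimates for $\tau Q$ and $\tau Q_x$.

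The remaining normal derivatives always come multiplied by $\phi$. By \eqref{comm},
\begin{equation}\label{conormal}
\phi G_v=\frac\phi v(tDG-SG)-t\phi G_x .
\end{equation}
Taking $G=m$, we see that
\[
\tau(wg)_v=2\phi_vg+2\phi m_v-2\phi(B''\zeta+B'\zeta_v)
\]
is $O(\tn\Phi^2)$ in $X_1$. The bound for $\tau R$ follows. Next,
\[
\tau Q_v=\tau(B\av V)_v-q_v\,\tau\phi_x-\tau q\,\p_x\phi_v-2\phi_vB\zeta_v+\av{\tau(wg)_v}-2\phi(B\zeta_v)_v .
\]
Apply \eqref{conormal} with $G=B\zeta_v$. All resulting terms are $O(\tn\Phi^2)$ in $X_0$, except $-2(\phi/v)\,tD(B\zeta_v)$. After division by $\tau$, the former are $O(\sigma^{-1}\tn\Phi^2)$ in $Y_1$ by (iii). The latter is $O(\tn\Phi^2)$ in $Y_1$ by (i) and (ii).

Every term is a bounded multilinear expression in $\Phi$ of degree at least two, which gives the estimate for differences. Finally, $\phi$, $w$ and $\av V$ vanish at $v=0$, and so does $Q$.
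\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

{\bf Step 1: construction.} Given $\Phi$, compute \eqref{nonlin} and let $\mathcal T\Phi$ be the solution given by Proposition \ref{lin}. By \eqref{datanorm} and Lemma \ref{NL}, there is $C_0$, independent of $\sigma$, such that on the unit ball
\begin{gather*}
\tn{\mathcal T\Phi}\le C_0\eps+C_0\sigma^{-1}\tn\Phi^2,\\
\tn{\mathcal T\Phi-\mathcal T\Phi'}\le C_0\sigma^{-1}(\tn\Phi+\tn{\Phi'})\tn{\Phi-\Phi'}.
\end{gather*}
Choose $\sigma=8C_0^2\eps$. For small $\eps$, the map $\mathcal T$ is a contraction of the ball of radius $2C_0\eps$. Its fixed point solves \eqref{aux}--\eqref{sys} on $[0,T_*]$, and $T_*\ge e^{c/\eps}$ if $c$ is small.

We have $|\zeta_v|+|q_v|+\tau(|\zeta_x|+|q|+|q_x|+|V_x|+|V_v|)\lesssim\eps$. By \eqref{meanm}, $|\p_t\Gamma|\lesssim\eps^2\tau^{-2}$, so that $|\zeta|\lesssim\eps$ as well. Proposition \ref{equiv} therefore yields a bounded field $u=(U-b(y),V)$ with bounded continuous gradient. The total vorticity $\Omega$ is transported by the corresponding $C^1$ flow. Thus $\omega=\Omega+b'$ is a classical solution of \eqref{euler} with bounded gradient.

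Every solution satisfies
\begin{equation}\label{meanu}
\p_t\av{u^x}=\av{u^y\omega}.
\end{equation}
The Biot--Savart law bounds $\wt u$ by $\omega$ in $L^\infty$. Uniqueness follows by applying Gronwall's inequality to the $L^\infty$ norms of the differences of $\omega$ and of $\av{u^x}$.

{\bf Step 2: the velocity.} For any $G$ we have $t\frac d{dt}\big(G(t,v/t)\big)=(SG)(t,v/t)$. Since $A$ is dilation invariant, for $j\ge1$
\[
\sup_{I_j}\|G\|\lesssim2^{-j}\int_{I_j}\big(\|G\|+\|SG\|\big)\,dt .
\]
Take $G=k\wt V_k$, sum over $k$, and use $\|\tau\wt V_x\|_{Y_1}\lesssim\eps$. Since $|\av V|\lesssim\eps^2\tau^{-2}$, we obtain $|V|+|V_x|\lesssim\eps\tau^{-2}$. In the original variables,
\[
\p_xu^y=V_x-\zeta_xV_v/h_v,\qquad\p_xu^x=-\p_yu^y=-V_v/h_v .
\]
This proves the velocity bounds in \eqref{rates}.

{\bf Step 3: the vorticity.} Along trajectories $\dot\omega=b''u^y$, so $|\omega|+|\p_yu^x|\lesssim\eps$. The estimate for $u^x-u_*$ now follows from \eqref{meanu} and Step 2. Along trajectories we also have
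\begin{align*}
\tfrac d{dt}\omega_x&=-u^x_x\omega_x-u^y_x\omega_y+b''u_x^y,\\
\tfrac d{dt}\omega_y&=-(b'+u^x_y)\omega_x-u^y_y\omega_y+(b''u^y)_y .
\end{align*}
Let $a_1$ and $a_2$ be the suprema of $|\omega_x|$ and $|\omega_y|/\tau$ for $t\le T_\eps$. Then
\[
a_1\lesssim\eps+\eps\log(1+T_\eps)(a_1+a_2),\qquad a_2\lesssim\eps+a_1+\eps a_2 .
\]
For small $c$ and $\eps_0$ this gives $a_1+a_2\lesssim\eps$. \qed

\subsection{Proof of Theorem \ref{thm2}}
Let $\theta(t,x)=\omega(t,x,0)$ and $L=\log(1/\eps)$. In Steps 1--3 we assume only that \eqref{rates} holds with a constant $M$ on an interval $[0,T]$, where $T\le e^{K/\eps}$. There $\eps$ is small, and constants may depend on $M$ and $K$. From \eqref{rates} and the boundary conditions,
\begin{equation}\label{near}
|u^y|\lesssim\eps y/\tau,\qquad|u^x|\lesssim\eps/\tau+\eps y,\qquad|\p_t\theta|\lesssim\eps^2/\tau .
\end{equation}

{\bf Step 1: the boundary layer.} Let $t\ge\eps^{-2}$ and $0\le Y\le Y_0:=\eps^{-1/3}$. Follow the particle located at $(x,Y/t)$ at time $t$ back to time $\eps t$. By \eqref{near}, its height at time $t'$ is $(Y/t)(1+O(\eps\log(t/t')))$. Its horizontal position at time $\eps t$ is therefore $x-\beta Y+O(\eps(Y+L))$, and its vorticity changes by $O(\eps^2)$ along the way.

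At time $\eps t$, the bound on $\p_y\omega$ shows that this vorticity differs by $O(\eps^2Y)$ from the value on the wall below the particle. Moreover $\theta(\eps t)=\theta(t)+O(\eps^2L)$. Hence
\begin{equation}\label{layer}
\omega(t,x,Y/t)=\theta(t,x-\beta Y)+O(\eps^2Y_0).
\end{equation}

{\bf Step 2: the velocity on the wall.} Incompressibility gives
\[
\int_0^{Y_0/t}\wt{u^x}\,dy=-\p_x^{-1}u^y(t,x,Y_0/t)=O(\eps t^{-2}).
\]
We have $\p_y\wt{u^x}=-\wt\omega+O(\eps t^{-2})$. Taylor's formula and \eqref{layer} then give
\begin{align*}
Y_0\,t\,u^x(t,x,0)&=\int_0^{Y_0}(Y_0-Y)\,\wt\theta(t,x-\beta Y)\,dY+O(\eps+\eps^2Y_0^3)\\
&=\beta^{-1}Y_0\,\p_x^{-1}\wt\theta(t,x)+O(\eps).
\end{align*}
Therefore, for $t\ge\eps^{-2}$,
\[
u^x(t,x,0)=(\beta\tau)^{-1}\big(\p_x^{-1}\wt\theta+O(\eps^{4/3})\big).
\]

{\bf Step 3: proof of (1) and (3).} Let $e=\theta-\Theta(\beta^{-1}\log\tau)$. By \eqref{explicit}, $|\Theta|+|\p_x\Theta|\lesssim\eps$ on the time interval considered. For $t\le\eps^{-2}$, \eqref{PJ} and \eqref{near} give $|e|\lesssim\eps^2L$. For later times,
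\[
(\p_t+u^x|_{y=0}\,\p_x)e=-(\beta\tau)^{-1}\big(\p_x^{-1}\wt e+O(\eps^{4/3})\big)\p_x\Theta .
\]
Since $\eps\log\tau\lesssim1$, Gronwall's inequality gives $|e|\lesssim\eps^{4/3}$ on $[0,T]$. With $M=C$ and $K=c$ this is (1).

The lower bound in (3) is Theorem \ref{thm1}. For the upper bound, let $\Theta_*$ solve \eqref{PJ} with data $\theta_*=\omega_*(\cdot,0)$, so that $\Theta(s)=\eps\Theta_*(\eps s)$. Suppose that $T_M(\eps)>e^{K/\eps}$ along a sequence $\eps\to0$. At $\tau=e^{K/\eps}$, the $M$-Lipschitz functions $\theta/\eps$ then converge uniformly to $\Theta_*(K/\beta)$.

Choose $\alpha$ with $\theta_*'(\alpha)\ne0$. Then $\theta_*(\alpha)<\max\theta_*$. By \eqref{explicit},
\[
\|\p_x\Theta_*(s)\|_{L^\infty}\ge|\theta_*'(\alpha)|\,\av{e^{s(\theta_*-\theta_*(\alpha))}}\longrightarrow\infty\qquad(s\to\infty).
\]
This is a contradiction for large $K$, which proves (3).

{\bf Step 4: proof of (2).} By \eqref{rates}, $\p_t\av\omega=-\p_y\av{u^y\omega}=O(\eps^2/\tau)$. We compare the heights $y$ and $0$ at time $\eps t$, when $|\p_y\omega|\lesssim\eps(1+\eps t)$. This gives
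\begin{equation}\label{low}
\av\omega(t,y)=\av{\theta(t)}+O(\eps^2L)\qquad\text{if }y\lesssim\eps\text{ and }\tau y\lesssim1 .
\end{equation}
Together with (1) and \eqref{explicit}, this proves (2) for $\tau\le1/y$.

For later times we return to the variable $v$. Expanding $\omega=g/h_v-B+b'(h)$ in $\zeta$ gives $\omega(t,x,h)=Bm+O(\eps^2)$. Since $|h-\av h|\lesssim\eps/\tau$ and $|\p_y\omega|\lesssim\eps\tau$,
\begin{equation}\label{meanv}
\av\omega\big(t,\av h(t,v)\big)=B(v)\av m(t,v)+O(\eps^2).
\end{equation}
By \eqref{meanm}, $v\p_t\av m=(S-t\p_t)\av{wg}$. Since $\|\tau^2wg\|_{X_1}\lesssim\eps^2$, it follows that
\[
\int_{I_j}v\,|\p_t\av m|\,dt\lesssim2^{-j}\eps^2 .
\]
Let $t\ge t_1:=1/y-1$, and choose $v\sim y$ with $\av h(t,v)=y$. Summing over $j$ gives $\av m(t,v)=\av m(t_1,v)+O(\eps^2)$. By \eqref{meanv} at the times $t$ and $t_1$, and by \eqref{low} at time $t_1$,
\[
\av\omega(t,y)=\av{\theta(t_1)}+O(\eps^2L).
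\]
Part (1) and \eqref{explicit} finish the proof. \qed

\appendix
\section{Proof of Lemma \ref{calc}}\label{app}

(i) Both $S$ and $D$ are derivations, and
\[
\binom{n_1+n_2}{n_1}\mu_{n_1+n_2,k_1+k_2}\le\mu_{n_1,k_1}\mu_{n_2,k_2}.
\]
The weights $W=\Lambda^r$ and $W=\Lambda^r\vartheta$ are nondecreasing and satisfy $W(\Lambda_1+\Lambda_2)\lesssim W(\Lambda_1)+W(\Lambda_2)$. By \eqref{CK},
\[
[FG]_{j,W}\lesssim[F]_{j,W}[G]_{j,1}+[F]_{j,1}[G]_{j,W}.
\]
The same holds with $(FG)$ and $(G)$ in place of $[FG]$ and $[G]$. We bound the factors with weight $1$ by their maximum over $j$.

(ii) This follows from $|k|\le\Lambda$, $\mu_{n,k}\lesssim\Lambda\mu_{n+1,k}$, \eqref{comm}, \eqref{CK} and $\int_{I_j}dt/\tau\le1$.

(iii) Write $\mu=\mu_{n,k}$. Since $\rho\le1$,
\begin{equation}\label{decay}
-\frac{\mu'}\mu=\frac\sigma\tau\Big(\frac n\rho+|k|\Big)\ge\frac{\sigma(\Lambda-1)}\tau .
\end{equation}
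The two bounds in \eqref{CK} give
\[
\Lambda\,(G/\tau)_{I_j,\mu}\lesssim\min(\Lambda,\sigma^{-1})[G]_{I_j,\mu}=\sigma^{-1}\vartheta\,[G]_{I_j,\mu}.
\]
Take $G=S^nF_k$, multiply by $\Lambda^r$, and sum over $n,k,j$ using the commutation rule.

(iv) Let $t_j=\min I_j$ and $G=S^nF_k$. By \eqref{duh},
\[
\mu(t_j)\|G(t_j)\|\le\mu(t_j)\|G(0)\|+\int_0^{t_j}\mu(t_j)\|DG(t)\|\,dt .
\]
Since $\mu$ is nonincreasing, this bounds the maximum in the norm of $X_r$. To bound the sum, we use \eqref{decay}: for every $t\ge0$,
\[
\sum_{j:\,t_j\ge t}\frac{\mu(t_j)}{\mu(t)}\le\sum_{j:\,t_j\ge t}\Big(\frac{1+t}{1+t_j}\Big)^{\sigma(\Lambda-1)}\lesssim\vartheta^{-1}.
\]
For $\Lambda\ge2$ we summed a geometric series. For $\Lambda=1$ we used $j_*\lesssim\sigma^{-1}$.

(v) Let $f=(D+2/\tau)F$, so that $D(\tau^2F)=\tau^2f$. By \eqref{duh} and the monotonicity of $\mu$, for $W\in\{\Lambda,\Lambda\vartheta\}$,
\[
[\tau^aF]_{j,W}\lesssim2^{(a-2)j}\|F(0)\|_{\rm in}+\sum_{l\le j}2^{(a-2)(j-l)}(\tau^af)_{l,W}.
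\]
Since $a<2$, convolution with this kernel is bounded on bounded sequences and on summable sequences.

(vi) Apply \eqref{hardy} to $(S+1)^nF_k$, and use \eqref{comm} and (ii). \qed

\end{document}
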